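\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all,cmtip]{xy}

\newcommand{\std}{{\operatorname{std}}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\sm}{{\operatorname{sm}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Leg}{\mathfrak{Leg}}
\newcommand{\Emb}{\mathfrak{Emb}}
\newcommand{\CStr}{\mathfrak{C}Str}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bI}{\mathbf{I}}

\newtheorem{theorem}{Theorem}[subsection]
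\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Spaces of Legendrian unknots and rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak homotopy type of every component of the space of Legendrian unknots in the standard contact $3$-sphere. The component with $k$ positive and $l$ negative stabilizations is $\U(2)\times\Rat_{\min(k,l)}$, where $\Rat_m$ is the space of based rational maps of degree $m$. In any tight contact $3$-manifold, the same space $\Rat_m$ measures the difference between Legendrian and smooth long unknots, and between spanning disks with a fixed characteristic foliation and smooth spanning disks. The case $\min(k,l)=0$ is due to Fern\'andez, Mart\'inez-Aguinaga and Presas. As applications, we compute the contactomorphism groups of all Legendrian unknot exteriors, and we obtain a non-contractible $2$-sphere of Legendrian unknots which is formally contractible.
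\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

By the theorem of Eliashberg and Fraser \cite{EF}, a Legendrian unknot $\Lambda$ in a tight contact $3$-manifold arises from the one with $\tb=-1$ by $k$ positive and $l$ negative stabilizations, where $\tb(\Lambda)=-1-k-l$ and $\rot(\Lambda)=k-l$. Put
\[
m(\Lambda):=\min(k,l)=-\tfrac12\big(\tb(\Lambda)+|\rot(\Lambda)|+1\big).
\]
Building on the work of Eliashberg and Mishachev \cite{EM}, Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP} described the spaces of such unknots, and of their convex spanning disks, when $m(\Lambda)=0$. This is exactly the case in which a spanning disk has only one possible dividing set. Their method was later applied to cables and Seifert fibered links by Fern\'andez and Min \cite{FM}. General constraints on the homotopy groups of Legendrian embedding spaces appear in \cite{FMPformal,MA}. To our knowledge, no component with $m(\Lambda)>0$ had been determined.

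When $m(\Lambda)>0$, a family of disks passes through non-convex disks, where the dividing set jumps. We show that these walls assemble into a classical space. Let $\Rat_m$ be the space of rational functions $a/b$, where $a,b\in\C[z]$ are coprime, $b$ is monic of degree $m$, and $\deg a<m$. Thus $\Rat_0$ is a point and $\Rat_1\simeq\NS^1$. For $m\geq1$ one has $\pi_1(\Rat_m)=\Z$, and Segal proved that $\pi_j(\Rat_m)\cong\pi_{j+2}(\NS^2)$ for $0<j<m$; see \cite{Segal}.

\subsection{Spaces of disks with Legendrian boundary}

Let $e$ be an embedding of $\D^2$ in the interior of $(M,\xi)$, with Legendrian boundary and characteristic foliation $\cF=e^*\xi$. Write $\Emb(\D^2,M)$ for the space of embeddings equal to $e$ near $\partial\D^2$, and $\Emb((\D^2,\cF),(M,\xi))$ for the subspace of those inducing $\cF$.

\begin{theorem}\label{thm:disks}
Let $(M,\xi)$ be tight and let $m=m(e(\partial\D^2))$. There is a homotopy fiber sequence
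\[
\Emb((\D^2,\cF),(M,\xi))\hookrightarrow\Emb(\D^2,M)\longrightarrow\Rat_m .
\]
In particular, the inclusion is a weak homotopy equivalence if and only if $m=0$.
\end{theorem}

\begin{remark}
We do not assume that $e$ is convex. For $m=0$ and convex $e$, the statement is \cite[Theorem 1.2.1]{FMP}. For $m>0$ it matters that the disk lies in the interior of $M$: for a properly embedded disk in a tight ball, the inclusion is always an equivalence \cite[\S6]{FMP}.
\end{remark}

\subsection{Legendrian embedding spaces}

Fix $p\in M$ and a unit vector $v\in\xi_p$. An embedding $\gamma$ of $\NS^1$ is \emph{long} if $\gamma(0)=p$ and $\gamma'(0)=v$. We write $\Leg_{(p,v)}(M,\xi,\Lambda)$ and $\Emb_{(p,v)}(\NS^1,M,\Lambda)$ for the components of $\Lambda$ in the spaces of long Legendrian and long smooth embeddings.

\begin{theorem}\label{thm:unknots}
For every long Legendrian unknot $\Lambda$ in a tight contact $3$-manifold, the homotopy fiber of
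\[
\Leg_{(p,v)}(M,\xi,\Lambda)\hookrightarrow\Emb_{(p,v)}(\NS^1,M,\Lambda)
\]
is weakly homotopy equivalent to $\Rat_{m(\Lambda)}$.
\end{theorem}

\begin{corollary}\label{cor:S3}
For every Legendrian unknot $\Lambda$ in $(\NS^3,\xi_\std)$ there are weak homotopy equivalences
\[
\Leg_{(p,v)}(\NS^3,\xi_\std,\Lambda)\simeq\Rat_{m(\Lambda)},\qquad
\Leg(\NS^3,\xi_\std,\Lambda)\simeq\U(2)\times\Rat_{m(\Lambda)} .
\]
\end{corollary}

So the fundamental group of $\Leg(\NS^3,\xi_\std,\Lambda)$ is $\Z^2$ whenever $m(\Lambda)>0$. Long Legendrian unknots with $m(\Lambda)\geq2$ form non-aspherical spaces, although long smooth unknots form a contractible one \cite{Hatcher}. The next consequence shows that formal invariants do not detect all families of unknots; compare the discussion in \cite{FMPloops}.

\begin{corollary}\label{cor:exotic}
If $m(\Lambda)=2$, for instance if $(\tb,\rot)=(-5,0)$, then $\pi_2\Leg(\NS^3,\xi_\std,\Lambda)\cong\Z$, and twice a generator is trivial in the space of formal Legendrian embeddings.
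\end{corollary}

\subsection{Tight solid tori}

Let $C(\Lambda)$ be the exterior of a Legendrian unknot in $(\NS^3,\xi_\std)$. Let $\CStr(C(\Lambda),\xi_\std)$ be the component of $\xi_\std$ in the space of contact structures on it, and $\Cont(C(\Lambda),\xi_\std)$ its contactomorphism group, both relative to the boundary.

\begin{corollary}\label{cor:tori}
There are weak homotopy equivalences
\[
\CStr(C(\Lambda),\xi_\std)\simeq\Rat_{m(\Lambda)},\qquad \Cont(C(\Lambda),\xi_\std)\simeq\Omega\Rat_{m(\Lambda)} .
\]
In particular, the contact mapping class group is $\Z$ when $m(\Lambda)>0$.
\end{corollary}

\subsection{Outline}

Section \ref{sec:basics} introduces a finite poset $\bI_{k,l}$, whose elements are the non-zero morphisms of the contact category of the disk \cite{HT}. Section \ref{sec:disks} shows that $\bI_{k,l}$ models the space of tight characteristic foliations on a disk. This is a parametric form of Honda's state traversal \cite{HondaGluing}, and the use of microfibrations follows \cite{FMP}. Sections \ref{sec:fields} and \ref{sec:contractible} contain the main new argument. There we identify $\bI_{k,l}$ with a space of planar vector fields whose zeros are the roots of two coprime polynomials. The results above are deduced in Section \ref{sec:proofs}. Transverse unknots are not treated.

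\textbf{Notation and conventions.} Contact structures are positive and cooriented. ``Contractible'' means non-empty and weakly contractible, and $\simeq$ denotes weak homotopy equivalence. A condition imposed near a closed set holds on a common neighborhood in compact families. We use freely the basic results of convex surface theory \cite{Giroux91,Honda}, including the fact that a characteristic foliation determines the contact germ along a surface up to a contractible choice.

\section{Basics: covers, slabs and intervals}\label{sec:basics}

\subsection{Microfibrations and covers}

By Weiss's lemma \cite{Weiss}, a Serre microfibration with contractible fibers is a Serre fibration, and hence a weak equivalence. We also use two facts about posets \cite{Quillen}. A non-empty poset in which any two elements have a lower bound is contractible; we call such a poset \emph{cofiltered}. A poset map $f$ is an equivalence if every $f^{-1}\{b:b\geq a\}$ is contractible.

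\begin{lemma}\label{lem:cover}
Let $\cP$ be a poset and $(U_a)_{a\in\cP}$ a family of open subsets of a Hausdorff space $U$. Assume that $\{a:u\in U_a\}$ is contractible for every $u\in U$. For a finite chain $c$ put $U_c=\bigcap_{a\in c}U_a$.
\begin{itemize}
\item[(i)] If every $U_c$ is contractible, then $U\simeq|\cP|$.
\item[(ii)] Let $(V_a)_{a\in\cP}$ be another such family in $V$. If $f:V\to U$ restricts to weak equivalences $V_c\to U_c$, then $f$ is a weak equivalence.
\end{itemize}
\end{lemma}
\begin{proof}
The spaces $U_c$ form a semi-simplicial space. The projection from its realization to $U$ is a microfibration \cite[\S2]{GRW} with contractible fibers. Levelwise weak equivalences induce weak equivalences of realizations.
\end{proof}

\subsection{Diagrams and slabs}

Fix $n\geq1$. Near $\partial\D^2$, with angular coordinate $\phi$ and inward coordinate $y$, set
\[
\beta_0=\sin(n\phi)\,dy-ny\cos(n\phi)\,d\phi .
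\]
This is the restriction to $z=0$ of the contact form $\beta_0+\cos(n\phi)\,dz$. The boundary is Legendrian with twisting $-n$. It carries $n$ positive elliptic points, the \emph{sources}, which alternate with $n$ negative ones, the \emph{sinks}.

A \emph{diagram} $\Gamma$ is an isotopy class of $n$ disjoint chords whose endpoints separate these $2n$ points. Its regions define non-crossing partitions $\pi_+(\Gamma)$ of the sources and $\pi_-(\Gamma)$ of the sinks, and either partition determines $\Gamma$. A source or sink is \emph{isolated} if it is alone in its part. The diagram has \emph{type} $(k,l)$ if $\pi_+$ has $k+1$ parts and $\pi_-$ has $l+1$ parts. Then $k+l=n-1$, and a convex disk with dividing set $\Gamma$ has boundary of rotation number $k-l$.

A \emph{slab} is a contact structure on $\D^2\times[-1,1]$ with convex top and bottom, such that every horizontal disk has foliation $\beta_0$ near its boundary. Slabs can be stacked. We write $\Gamma\to\Gamma'$, and speak of a \emph{move}, if attaching a bypass from above changes $\Gamma$ into $\Gamma'$. We need the following results.
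\begin{itemize}
\item[(S1)] A tight slab with bottom $\Gamma$ and top $\Gamma'$ exists if and only if edge rounding produces a connected dividing set. It is then unique up to isotopy and Giroux flexibility \cite{Eliashberg,Honda}. We write $\Gamma\Rightarrow\Gamma'$ and denote the slab by $[\Gamma,\Gamma']$.
\item[(S2)] Every tight slab is a stack of bypass layers \cite{HondaGluing}; see also \cite[\S2]{HT}.
\item[(S3)] Attaching a bypass to a convex sphere with connected dividing set either disconnects the dividing set or adds an invariant collar \cite[\S1]{HondaGluing}.
\end{itemize}

Edge rounding joins each source $s$ of the bottom to an adjacent sink $s^+$ of the top, always on the same side. Let $G(\Gamma)$ be any forest on the set of sinks whose components are the parts of $\pi_-(\Gamma)$. Let $E(\Gamma)$ be such a forest for $\pi_+(\Gamma)$, transported to the sinks by $s\mapsto s^+$. In type $(k,l)$ these forests have $k$ and $l$ edges respectively. The dividing set of a sphere is connected exactly when its negative region is a disk. Hence
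\begin{equation}\label{eq:tree}
\Gamma_0\Rightarrow\Gamma\quad\Longleftrightarrow\quad G(\Gamma)\cup E(\Gamma_0)\text{ is a tree.}
\end{equation}
Using the positive region instead, $\Gamma\Rightarrow\Gamma_1$ is the same condition with $\pi_+(\Gamma_1)$ transported in the opposite direction. In particular, $\Rightarrow$ preserves the type.

A move takes place in a hexagon, that is, a disk with $n=3$, and it cyclically permutes the three diagrams of type $(1,1)$ there. Let $s,t=s^+,s'$ be consecutive points of the hexagon. The three diagrams are those in which $s$, $s'$, or $t$ is isolated. By \eqref{eq:tree}, the first does not satisfy $\Rightarrow$ with the third. This fixes the direction:
\begin{itemize}
\item[(H)] In a hexagon, the diagram with $s$ isolated moves to the diagram with $s'$ isolated.
\end{itemize}

\subsection{Intervals}

An \emph{interval} is a pair $N=(\Gamma_-,\Gamma_+)$ with $\Gamma_-\Rightarrow\Gamma_+$; we identify it with its tight slab. Let $I(N)$ be the set of $\Gamma$ for which $N$ is the stack of $[\Gamma_-,\Gamma]$ and $[\Gamma,\Gamma_+]$. Write $N\leq N'$ if $N'$ is a stack of three slabs with $N$ in the middle. Let $\bI_{k,l}$ be the poset associated with this preorder on the intervals of type $(k,l)$.

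\begin{lemma}\label{lem:moves}
Let $N=(\Gamma_-,\Gamma_+)$ be an interval.
\begin{itemize}
\item[(i)] If $\Gamma_0\to\dots\to\Gamma_r$ and $\Gamma_-\Rightarrow\Gamma_i$ for all $i$, then stacking these bypass layers on $[\Gamma_-,\Gamma_0]$ gives $[\Gamma_-,\Gamma_r]$.
\item[(ii)] $\Gamma\in I(N)$ if and only if $\Gamma$ occurs in a sequence of moves from $\Gamma_-$ to $\Gamma_+$ whose terms all satisfy $\Gamma_-\Rightarrow\Gamma_i$.
\item[(iii)] Let $\Gamma\to\Gamma'$. If $\Gamma'\in I(N)$ and $\Gamma_-\Rightarrow\Gamma$, then $\Gamma\in I(N)$. If $\Gamma\in I(N)$ and $\Gamma'\Rightarrow\Gamma_+$, then $\Gamma'\in I(N)$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is (S3), and (ii) follows from (i) and (S2). For (iii), part (i) shows that $[\Gamma_-,\Gamma']$ is $[\Gamma_-,\Gamma]$ with the bypass on top. The second statement is the same argument upside down.
\end{proof}

Now let $n\geq3$, and let $t',s,t=s^+,s'$ be consecutive points, with $s$ a source. If $t$ is not isolated in $\Gamma$, join the two chord ends adjacent to $t$. This deletes $t$ from $\pi_-(\Gamma)$ and merges $s$ with $s'$. It yields a diagram $\Gamma^*$ of type $(k-1,l)$. Conversely, for $\Delta$ of type $(k-1,l)$, let $\Delta^\sharp$ be obtained by inserting $s$ as an isolated source, so that $t$ joins the part of $t'$. Then $(\Delta^\sharp)^*=\Delta$.

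\begin{lemma}\label{lem:fold}
Let $N=(\Gamma_-,\Gamma_+)$ be an interval with $s$ isolated in $\Gamma_-$.
\begin{itemize}
\item[(i)] $\Gamma_-\Rightarrow\Gamma$ if and only if $t$ is not isolated in $\Gamma$ and $\Gamma_-^*\Rightarrow\Gamma^*$.
\item[(ii)] $N^*=(\Gamma_-^*,\Gamma_+^*)$ is an interval, and $\Delta\in I(N^*)$ if and only if $\Delta^\sharp\in I(N)$.
\end{itemize}
\end{lemma}
\begin{proof}
No edge of $E(\Gamma_-)$ meets $t$, so $\Gamma_-\Rightarrow\Gamma$ forces $t$ to be non-isolated in $\Gamma$. If it is non-isolated, choose $G(\Gamma)$ with $t$ as a leaf. Deleting this leaf from the graph in \eqref{eq:tree} gives the graph of the pair $(\Gamma_-^*,\Gamma^*)$. This proves (i).

Both $*$ and $\sharp$ glue a fixed picture along the boundary, so they take moves to moves. If $\Delta^\sharp\in I(N)$, apply $*$ to a sequence as in Lemma \ref{lem:moves}(ii), and use (i). Conversely, apply $\sharp$ to such a sequence for $\Delta\in I(N^*)$. The result runs from $\Gamma_-$ to $(\Gamma_+^*)^\sharp$. Consider the hexagon formed by a collar of the boundary arc from $t'$ to $s'$. In it, $\Gamma_+$ restricts to the diagram with $s'$ isolated, and replacing this by the one with $s$ isolated gives $(\Gamma_+^*)^\sharp$. By (H) we can append the move $(\Gamma_+^*)^\sharp\to\Gamma_+$. All terms satisfy $\Gamma_-\Rightarrow\Gamma_i$ by (i).
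\end{proof}

\section{From disks to intervals}\label{sec:disks}

The parametric input is the theorem of Eliashberg and Mishachev \cite{EM}, in the form given in \cite[\S4]{FMP}: the space of tight contact structures on a $3$-ball which agree with a given tight one near the boundary is contractible.

\subsection{Tight foliations}

For an interval $N$, let $\cT_N$ be the space of $1$-forms on $\D^2$ which equal $\beta_0$ near the boundary and are induced on $\D^2\times\{0\}$ by a contact form of some tight slab with ends $N$. Let $\cT=\bigcup_N\cT_N$, and let $\cT_{k,l}$ be the union over the intervals of type $(k,l)$.

\begin{proposition}\label{prop:T}
The space $\cT$ is the disjoint union of the open subsets $\cT_{k,l}$ with $k+l=n-1$, and $\cT_{k,l}\simeq|\bI_{k,l}|$.
\end{proposition}
\begin{proof}
Fix a tight slab with ends $N$. Consider the space of tight contact forms which agree with it near $\partial(\D^2\times[-1,1])$. This space is contractible. By Giroux flexibility, restriction to $\D^2\times\{0\}$ maps it onto $\cT_N$.

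A small change of the restriction extends, by a cut-off, to a small change of the contact form, and tightness is preserved by Gray stability. So $\cT_N$ is open and the restriction map is a microfibration. Up to the contractible choice of a germ along the middle disk, a fiber is the product of the spaces of tight structures on the two halves. Indeed, this product is connected and contains a pair whose union is tight, so all unions are tight. The fibers are therefore contractible, and so is $\cT_N$.

If $N\leq N'$, then $\cT_N\subseteq\cT_{N'}$. If $\beta\in\cT_{N_1}\cap\cT_{N_2}$, the two slabs have isomorphic germs along the middle disk. Take a thin common neighborhood of that disk, and perturb its top and bottom to be convex. This is an interval $N\leq N_1,N_2$ with $\beta\in\cT_N$. Hence $\{N:\beta\in\cT_N\}$ is cofiltered, and Lemma \ref{lem:cover}(i) applies.
\end{proof}

\subsection{Based disks}

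Let $(M,\xi)$ be tight. An embedding $e$ of $\D^2$, or of a germ along $\partial\D^2$, into the interior of $M$ is \emph{based} if its boundary is long and its oriented tangent plane at $p$ is $\xi_p$. The space $\cE^\sm$ of based disks is contractible, by shrinking to the base point. Let $\cA^\sm$ be the space of their germs along $\partial\D^2$. The restriction $\cE^\sm\to\cA^\sm$ is a fibration with fiber $\Emb(\D^2,M)$. These germs all define the Seifert framing, so $\cA^\sm\simeq\Emb_{(p,v)}(\NS^1,M,\Lambda)$.

Let $\cF$ be the foliation of a based disk with Legendrian boundary $\Lambda$. Write $\cE_\cF\subseteq\cE^\sm$ and $\cA_\cF\subseteq\cA^\sm$ for the subspaces inducing $\cF$. For convex disks, part (i) below is essentially \cite[Lemma 8.1.1]{FMP}.

\begin{lemma}\label{lem:based}
The following statements hold.
\begin{itemize}
\item[(i)] $\cE_\cF$ is contractible.
\item[(ii)] Restriction to the boundary is a weak equivalence from $\cA_\cF$ to the space of all long Legendrian unknots with $\tb=\tb(\Lambda)$.
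\end{itemize}
\end{lemma}
\begin{proof}
(i) Fix $e\in\cE_\cF$. Then $\cE_\cF$ is equivalent to the space of germs, along the image of $e$, of contact embeddings into $M$ which fix $(p,v)$. This image has a basis of ball neighborhoods whose boundary is a standard convex sphere. They are tight, so they are Darboux balls \cite{Eliashberg}. For each of them, the space of contact embeddings fixing $(p,v)$ is contractible by the contact Alexander trick.

(ii) The restriction is surjective by the Legendrian neighborhood theorem, and it is a fibration by contact isotopy extension. Its fiber is equivalent to the group of germs of contactomorphisms of $J^1\NS^1$ which fix the zero section pointwise. Conjugation by the fiberwise dilations retracts this group onto the convex set of maps $(x,y,z)\mapsto(x,fy+f'z,fz)$ with $f=f(x)>0$.
\end{proof}

\begin{proposition}\label{prop:fiber}
Let $\Lambda$ be a long Legendrian unknot with $\tb=-1-k-l$ and $\rot=k-l$. If $|\bI_{k,l}|$ is connected, the homotopy fiber in Theorem \ref{thm:unknots} is weakly equivalent to $|\bI_{k,l}|$.
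\end{proposition}
\begin{proof}
Let $n=k+l+1$, and let $\cE$ be the space of based disks with foliation $\beta_0$ near the boundary. It is the preimage of $\cA_{\beta_0}$ under the fibration $\cE^\sm\to\cA^\sm$, whose total space is contractible. By Lemma \ref{lem:based}(ii), $\cE$ is the homotopy fiber of the inclusion of the long Legendrian unknots with $\tb=-n$ into the long smooth unknots.

Add to $e\in\cE$ the contractible choice of a $1$-form which defines its foliation and equals $\beta_0$ near the boundary. This gives a map $\cE\to\cT$. It is a microfibration by Gray stability. It is onto, because a tight slab embeds in a Darboux ball. Its fibers are contractible by Lemma \ref{lem:based}(i). Thus $\cE\simeq\cT$.

The Euler class of a tight structure vanishes on spheres \cite{Eliashberg}, so the rotation number does not depend on the spanning disk. The part of $\cE$ lying over the component of $\Lambda$ is therefore a non-empty union of components of $\cT_{k,l}$. Now apply Proposition \ref{prop:T}.
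\end{proof}

\section{Saddle fields on a polygon}\label{sec:fields}

\subsection{Saddle fields}

A \emph{polygon} is a compact disk in $\C$ with smooth sides and convex corners. It is a \emph{block} for a vector field if the field is transverse to every closed side and points alternately inwards and outwards. The sides are then called \emph{entrances} and \emph{exits}. The field has total index $1-j$ in a block with $2j$ sides.

Let $P$ be a polygon with $2n$ sides, labelled cyclically by the sources and sinks, and let $k+l=n-1$. A \emph{saddle field} on $P$ consists of
\begin{itemize}
\item coprime monic polynomials $f_+$ and $f_-$ of degrees $l$ and $k$, with roots in the interior of $P$, and
\item a smooth function $g:P\to\C^*$,
\end{itemize}
such that $P$ is a block for $x=g\,\overline{f_+f_-}$, with the sources as entrances. The roots of $f_+$ are the \emph{positive} zeros of $x$, and those of $f_-$ the \emph{negative} zeros. Let $\cX=\cX_{k,l}(P)$ be the space of saddle fields with the $C^\infty$ topology. We call two fields \emph{$C^0$-close} if their polynomials are close and their functions $g$ are uniformly close.

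\begin{lemma}\label{lem:X}
$\cX\simeq\Rat_{\min(k,l)}$.
\end{lemma}
\begin{proof}
Fix $f_\pm$. At each point of $\partial P$, transversality confines $\arg g$ to an open interval. Up to $2\pi i\Z$, the function $\log g$ thus ranges over a convex set, which is non-empty because $k+l=n-1$. By Weiss's lemma, $\cX$ is equivalent to the space of pairs $(f_+,f_-)$, and we may let the roots range over all of $\C$. If, say, $l\geq k$, write $f_+=qf_-+a$ with $\deg a<k$. Then $(f_+,f_-)\mapsto(a/f_-,q)$ identifies this space with $\Rat_k\times\C^{l-k}$.
\end{proof}

A zero of multiplicity $w$ has index $-w$. Passing to polar coordinates shows that it has $w+1$ incoming and $w+1$ outgoing separatrices, and arbitrarily small block neighborhoods with $2w+2$ sides. A \emph{connection} is an orbit joining two zeros. A \emph{broken orbit} is a chain of orbits, each starting at the zero where the previous one ends. A field is \emph{generic} if it has simple zeros and no connections. Generic fields are dense.

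\begin{lemma}\label{lem:dyn}
Let $x\in\cX$.
\begin{itemize}
\item[(i)] The connections form a forest. In each time direction, every orbit tends to a zero or leaves $P$.
\item[(ii)] A broken orbit which leaves a block $T\subseteq P$ never returns to $T$.
\item[(iii)] If $x$ is generic, the unstable manifolds of the zeros in a block form a spanning tree on the set of its exits.
\item[(iv)] The field $e^{i\theta}x$ has a connection for only finitely many small $\theta$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that a disk is bounded alternately by $r$ orbit segments and $r$ arcs, each running along an exit of $P$ or along the outside of a block. Let $c$ be the number of block corners on these arcs. By Poincar\'e--Hopf, the total index in the disk is $1+(c-r)/2$. All zeros have negative index, so $c<r$. For the same reason there is no closed orbit.

Surround the zeros by small blocks. A cycle of connections, or a broken orbit returning to $T$, would give such a disk with a corner on every arc, so that $c\geq r$. With Poincar\'e--Bendixson, this proves (i) and (ii). For (iii), take the block as $P$. A cycle with $j$ edges would give $r=c=2j$. So there is no cycle, and there is one edge fewer than there are exits.

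For (iv), suppose that connections of two rotations of $x$ join the same two zeros and have different images. They are nowhere tangent, so they bound a bigon with angles $\alpha_1,\alpha_2>0$. Along each side, $x$ makes a constant angle with the tangent line. Let $w_1,w_2\geq0$ be the vanishing orders of $x$ at the corners. Then the total index inside the bigon is $\big((w_1+1)\alpha_1+(w_2+1)\alpha_2\big)/2\pi>0$, which is impossible.
\end{proof}

\subsection{The interval of a saddle field}

Let $x$ be generic. The unstable manifolds of its negative zeros form a forest $G(x)$ with $k$ edges on the sinks. The stable manifolds of its positive zeros form a forest with $l$ edges on the sources, disjoint from $G(x)$. Their components are the partitions $\pi_\mp$ of a diagram $\Gamma(x)$ of type $(k,l)$. This is Giroux's construction of the dividing set \cite{Giroux91}.

For any $x\in\cX$, let $\cG(x)$ be the set of diagrams of generic fields arbitrarily $C^0$-close to $x$. There are finitely many diagrams, so $\cG(y)\subseteq\cG(x)$ for all $y$ in a $C^0$-neighborhood of $x$. Therefore
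\[
\cX_N:=\{x\in\cX:\cG(x)\subseteq I(N)\}
\]
is open, and $\cX_N\subseteq\cX_{N'}$ when $N\leq N'$.

\begin{lemma}\label{lem:cap}
For every $x$ there is a diagram $\Gamma_0$ with $\Gamma_0\Rightarrow\Gamma$ for all $\Gamma\in\cG(x)$. If $x$ has no connections, then $\cG(x)$ has a single element.
\end{lemma}
\begin{proof}
For a zero $c$ of $x$, let $B(c)$ be the set of sinks reached from $c$ by broken orbits. Choose a generic field $y_c$ that is $C^0$-close to $x$. The unstable manifolds of its zeros near $c$ are edges with endpoints in $B(c)$.

We claim that these edges, together with those chosen for the zeros downstream of $c$, connect $B(c)$. Argue by induction, starting downstream. An outgoing separatrix of $c$ reaches a sink or a zero $c'$. In the second case, the separatrices of $y_c$ which follow it end in $B(c')$, which is already connected. Lemma \ref{lem:dyn}(iii), applied to a small block around $c$, shows that the edges near $c$ join all the outgoing directions. This proves the claim.

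So the components of the graph of all these edges do not depend on the fields $y_c$. Taking all $y_c$ equal shows that the graph is connected, and it has $n-1$ edges, so it is a tree. Use one fixed $y_0$ at all positive zeros. Its edges form a non-crossing forest with $l$ edges, which is $E(\Gamma_0)$ for some $\Gamma_0$. Using an arbitrary $y$ at the negative zeros, \eqref{eq:tree} gives $\Gamma_0\Rightarrow\Gamma(y)$.

If there are no connections, the components of $G(y)$ are generated by the sets $B(c)$ with $c$ negative, for every $y$.
\end{proof}

\begin{proposition}\label{prop:least}
For every $x\in\cX$ there is a least interval $N$ with $x\in\cX_N$. Moreover, $\cG(x)$ is connected by moves between its elements.
\end{proposition}
\begin{proof}
Choose a small $\varepsilon>0$ such that $e^{\pm i\varepsilon}x$ has no connections, and let $\Delta_\pm$ be the only element of $\cG(e^{\pm i\varepsilon}x)$. Given $\Gamma\in\cG(x)$, take a generic $y$ very $C^0$-close to $x$ with $\Gamma(y)=\Gamma$. Consider the path $e^{i\theta}y$ for $|\theta|\leq\varepsilon$. After perturbing $y$, its finitely many connections occur one at a time. The diagrams along the path lie in $\cG(x)$, and they run from $\Delta_-$ through $\Gamma$ to $\Delta_+$.

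Crossing a connection which starts at a positive zero does not affect $G$. Crossing one between two negative zeros slides one edge of $G$ over another and preserves the components. A connection from a negative zero to a positive zero has a hexagonal block neighborhood. Extend the regions of the diagram to this hexagon along its six outer separatrices. The diagram is then unchanged outside the hexagon, while inside it passes from one diagram of type $(1,1)$ to another. This is the familiar correspondence between retrograde connections and bypasses \cite{Giroux00,HH}.

As $\theta$ increases, outgoing separatrices move to the left and incoming ones to the right. So all these changes are moves in the same direction. After reversing $\theta$ if necessary, we have
\[
\Delta_-\to\dots\to\Gamma\to\dots\to\Delta_+\qquad\text{within }\cG(x).
\]
By Lemmas \ref{lem:cap} and \ref{lem:moves}(i), the stack of these layers is tight. Hence $N_x=(\Delta_-,\Delta_+)$ is an interval and $x\in\cX_{N_x}$.

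If $x\in\cX_N$ with $N=(\Gamma_-,\Gamma_+)$, Lemma \ref{lem:moves}(i) shows that $[\Gamma_-,\Delta_+]$ is $[\Gamma_-,\Delta_-]$ with $N_x$ on top. Since $\Delta_+\in I(N)$, we get $N_x\leq N$.
\end{proof}

\section{The saddle fields of an interval}\label{sec:contractible}

\subsection{Statement and first reductions}

\begin{proposition}\label{prop:main}
For every polygon $P$ and every interval $N=(\Gamma_-,\Gamma_+)$, the space $\cX_N$ is contractible.
\end{proposition}

The proof is by induction on $n$ and occupies this section. If $kl=0$, there is only one diagram, and $\cX_N=\cX$ is contractible by Lemma \ref{lem:X}. Assume that $k,l\geq1$. An outermost chord of $\Gamma_-$ cuts off an isolated source or sink. Replacing $x$ by $-x$ and exchanging all signs does not affect diagrams, moves or $\Rightarrow$. So we may assume that it is a source $s$. We use the notation $t',s,t,s'$ and $N^*$ of Lemma \ref{lem:fold}.

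The plan is to deform $\cX_N$ until a single negative zero is attached to $t$, and then to cut off this zero together with $t$. The following observation lets us check membership in $\cX_N$ by the tree criterion \eqref{eq:tree}.

\begin{lemma}\label{lem:clopen}
Let $\cX^N$ be the set of $x$ such that $\Gamma_-\Rightarrow\Gamma$ and $\Gamma\Rightarrow\Gamma_+$ for all $\Gamma\in\cG(x)$. Then $\cX_N$ is open and closed in $\cX^N$.
\end{lemma}
\begin{proof}
Let $x\in\cX^N$. By Proposition \ref{prop:least} and Lemma \ref{lem:moves}(iii), the set $\cG(x)$ is either contained in $I(N)$ or disjoint from it. Both alternatives are open.
\end{proof}

\subsection{Pockets}

A \emph{pocket} is a polygon $T\subseteq P$ with at least four sides, which has $t$ as a side, is a neighborhood of $t$ in $P$, and meets $\partial P$ only in $t$ and in segments of $s$ and $s'$. It is a \emph{pocket for $x$} if it is a block for $x$ and contains no positive zero. The \emph{outside datum} of $x$ is then its restriction to the closure of $P\setminus T$, with the signs of the zeros. A \emph{filling} of this datum is any saddle field which restricts to it and has $T$ as a pocket.

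If $T$ has $d+1$ exits, a filling consists of $d$ unordered points in the interior of $T$ and a choice of $\log g$ in a convex set, as in Lemma \ref{lem:X}. So the space of fillings is contractible. Passing to the outside datum is a microfibration, hence a weak equivalence over every open set of data.

We call $T$ \emph{safe} for $x$ if all fillings of all data in some $C^0$-neighborhood of the datum of $x$ lie in $\cX_N$. This is an open condition, and it depends only on the outside datum. A pocket for $x$ that is contained in a safe one is safe.

Let $S$ be a set of separatrices of $x$ which end in $t$. Let $K_S$ be the union of $t$, these separatrices and their initial zeros. Add to $K_S$ short initial segments of the other outgoing separatrices of those zeros. A neighborhood of the result, of width $\delta$ and tapering in the direction of the flow, is a block. Its exits are $t$ and short transversals at the ends of the segments. We call it a \emph{thin block} around $K_S$. The segments are fixed first, and then $\delta$ is taken small. By Lemma \ref{lem:dyn}(ii), different separatrices ending in $t$ start at different zeros.

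\begin{lemma}\label{lem:attached}
If $x\in\cX_N$, then some separatrix of a negative zero ends in $t$.
\end{lemma}
\begin{proof}
Suppose not. Let $T$ be a thin block around all separatrices ending in $t$, so that the zeros in $T$ are positive. A broken orbit from a negative zero can enter $T$ only along an incoming separatrix of one of these zeros.

Perturb $x$ slightly in a flow box on each such separatrix inside $T$. Do so in such a way that the arriving orbit passes the zero and leaves $T$ through an exit other than $t$. It never returns, by Lemma \ref{lem:dyn}(ii). For the perturbed field, no broken orbit joins a negative zero to $t$. So $t$ is isolated in some diagram of $\cG(x)$, contradicting Lemma \ref{lem:fold}(i).
\end{proof}

\begin{lemma}\label{lem:safe}
Let $x\in\cX_N$, and let $S$ be a non-empty set of separatrices from negative zeros to $t$. Then sufficiently thin blocks $T$ around $K_S$ are safe.
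\end{lemma}
\begin{proof}
Let $E$ be either of the two forests with $l$ edges which express $\Gamma_-\Rightarrow\Gamma$ and $\Gamma\Rightarrow\Gamma_+$ in \eqref{eq:tree}. We show that $G(y)\cup E$ is a tree for every generic filling $y$ of a datum close to that of $x$. All fillings of a small connected neighborhood of this datum then lie in $\cX^N$. They form a connected set containing $x$, so the result follows from Lemma \ref{lem:clopen}.

Let $T$ have $d$ exits besides $t$. Define a graph $H$ on the sinks, depending only on the outside datum of $y$. Its edges are those of $E$ and those of the negative zeros outside $T$, where a separatrix which enters $T$ is declared to end at $t$. It has $n-1-d$ edges, and hence at least $d+1$ components.

Choose a generic point on each of the $d$ exits. Their orbits do not return to $T$, so they end in sinks $t_1,\dots,t_d$ determined by the outside datum. Extend this datum to a field $C^0$-close to $x$. Its separatrices stay close to broken orbits of $x$. So those leaving $T$ through the $j$-th exit run along the whole flow box of fixed length which precedes that exit. A perturbation of $C^0$-size $O(\delta)$ inside these boxes steers all of them arbitrarily close to the chosen points.

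We obtain a generic filling $y_0$ with $\Gamma(y_0)\in\cG(x)$, in which every separatrix leaving through the $j$-th exit ends in $t_j$. The graph $G(y_0)\cup E$ is a tree. It is obtained from $H$ by adding edges among $t,t_1,\dots,t_d$ and moving some endpoints from $t$ to some $t_j$. Hence each component of $H$ contains one of $t,t_1,\dots,t_d$. There are at least $d+1$ components, so these sinks lie in distinct components $C_0,C_1,\dots,C_d$, and there are no others. Varying one of the chosen points at a time, we see that \emph{every} generic point of the $j$-th exit flows to $C_j$.

Now return to $y$. The graphs $C_1,\dots,C_d$ are subgraphs of $G(y)\cup E$. By Lemma \ref{lem:dyn}(iii), the zeros of $y$ in $T$ join them to each other and to $t$. A separatrix entering $T$ ends in $t$ or in some $C_j$, so every vertex of $C_0$ is joined to them as well. Thus $G(y)\cup E$ is connected. It has $n-1$ edges, so it is a tree.
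\end{proof}

Let $\cP$ be the poset of pockets, where $T<T'$ if $T$ lies in the interior of $T'$ relative to $P$.

\begin{lemma}\label{lem:poset}
For $x\in\cX_N$, the poset of safe pockets for $x$ is contractible.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the set of separatrices from negative zeros to $t$. It is non-empty by Lemma \ref{lem:attached}. For a safe pocket $T$, let $S(T)\subseteq\Sigma$ consist of those contained in $T$. This set is non-empty. Otherwise the backward flow would map $t$ continuously to the union of the entrances of $T$, whereas the two ends of $t$ lie on different entrances.

So $T\mapsto S(T)$ is a poset map to the contractible poset of non-empty subsets of $\Sigma$. Every pocket with $S(T)\supseteq S$ is a neighborhood of $K_S$. By Lemma \ref{lem:safe}, the poset $\{T:S(T)\supseteq S\}$ is cofiltered. Quillen's criterion concludes the proof.
\end{proof}

\subsection{Cutting off a zero}

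Let $\cJ$ be the space of arcs $J$ from $s$ to $s'$ which cut off a neighborhood $T_J$ of $t$, and which form a smooth arc $\bar s$ together with the remaining parts of $s$ and $s'$. This space is contractible, as is the subspace of arcs inside a given pocket. The closure $P_J$ of $P\setminus T_J$ is a polygon with $2n-2$ sides, having $\bar s$ as a source.

Although two of its corners are cusps, we treat $T_J$ as a four-sided pocket with exits $t$ and $J$. If it is a pocket for $x$, it contains a single negative zero, and the outside datum is a saddle field $x'\in\cX_{k-1,l}(P_J)$.

For generic $x'$ and generic $\mu\in\bar s$, let $\Gamma(x',\mu)$ be the diagram obtained by adding $t$ to the part of $\pi_-(\Gamma(x'))$ which contains the sink reached from $\mu$. A generic filling of $T_J$ has this diagram, where $\mu$ is the point at which the outgoing separatrix of its zero crosses $J$. Every interior point of $J$ can occur as this crossing point.

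Call an arbitrary pair $(x',\mu)$ \emph{admissible} if all generic pairs in some $C^0$-neighborhood of it have their diagram in $I(N)$. Then
\begin{equation}\label{eq:safe}
T_J\text{ is safe for }x\quad\Longleftrightarrow\quad(x',\mu)\text{ is admissible for all }\mu\in J .
\end{equation}
At an endpoint of $J$, one uses that a small displacement of $\mu$ can be absorbed in a $C^0$-small change of $x'$. Admissibility is open in $\mu$. So if $T_J$ is safe, then so are the slightly larger pockets cut off by arcs parallel to $J$. It follows that
\[
\cY=\{(x,J):T_J\text{ is a safe pocket for }x\}
\]
is open in $\cX_N\times\cJ$.

\begin{lemma}\label{lem:YX}
The projection $\cY\to\cX_N$ is a weak equivalence.
\end{lemma}
\begin{proof}
For $T\in\cP$, let $U_T\subseteq\cX_N$ be the set of fields for which $T$ is a safe pocket. Let $V_T\subseteq\cY$ be the set of pairs with $x\in U_T$ and $T_J$ in the relative interior of $T$. The first family satisfies the hypothesis of Lemma \ref{lem:cover} by Lemma \ref{lem:poset}. The second does too, since $T_J$ has arbitrarily small safe neighborhoods, which makes the relevant posets cofiltered.

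Let $c$ be a chain with least element $T$. Then $U_c$ is the set of all fillings of an open set $B$ of outside data for $T$. Hence $U_c\to B$ is a weak equivalence.

The map $V_c\to B$ is also a microfibration. Its fiber consists of an arc $J$ inside $T$ and a filling having $T_J$ as a pocket; safety of $T_J$ is inherited from $T$. For fixed $J$, we choose one root in $T_J$, the other roots in $T\setminus T_J$, and $\log g$ in a convex set. These choices are contractible, and so is the choice of $J$. Thus $V_c\to B$ is a weak equivalence, and so is $V_c\to U_c$. Apply Lemma \ref{lem:cover}(ii).
\end{proof}

\begin{lemma}\label{lem:slide}
The fiber of $\cY\to\cJ$ over $J$ is weakly equivalent to $\cX_{N^*}\subseteq\cX_{k-1,l}(P_J)$.
\end{lemma}
\begin{proof}
By \eqref{eq:safe} and the contractibility of the spaces of fillings, the fiber is equivalent to the space $A$ of fields $x'$ such that $(x',\mu)$ is admissible for all $\mu\in J$. Order $\bar s$ starting from its corner with $t'$.

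We claim that admissibility is preserved when $\mu$ decreases. It suffices to consider generic $x'$. All the diagrams $\Gamma(x',\mu)$ have the same image $\Gamma(x')$ under $*$. By Lemma \ref{lem:fold}(i), if one of them satisfies $\Gamma_-\Rightarrow\Gamma(x',\mu)$, then all do.

The diagram changes only when $\mu$ crosses an incoming separatrix of a positive zero. The change then takes place in a hexagon containing that zero and the zero next to $t$. In this hexagon, $s$ is isolated for the smaller values of $\mu$, and $s'$ for the larger ones. By (H), the move goes from smaller to larger $\mu$. The claim follows from Lemma \ref{lem:moves}(iii).

Hence $A$ is the set of $x'$ for which $(x',\mu_1)$ is admissible, where $\mu_1=\max J$. For $\mu$ near the beginning of $\bar s$, the orbit of $\mu$ leaves through $t'$, so $\Gamma(x',\mu)=\Gamma(x')^\sharp$. By Lemma \ref{lem:fold}(ii), such a pair is admissible exactly when $x'\in\cX_{N^*}$. In particular, $A\subseteq\cX_{N^*}$.

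Given a compact family in $\cX_{N^*}$, choose an isotopy $\varphi_\tau$ of $P_J$ which moves $\mu_1$ monotonically along $\bar s$ until it is sufficiently close to the beginning. Take it supported in a collar of $\bar s$ containing no zeros of the family. The pair $(\varphi_\tau^*x',\mu_1)$ is admissible exactly when $(x',\varphi_\tau(\mu_1))$ is. So the homotopy $\varphi_\tau^*x'$ stays in $\cX_{N^*}$, keeps members of $A$ in $A$, and ends in $A$. Thus $A\hookrightarrow\cX_{N^*}$ is a weak equivalence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Since $\cY$ is open in $\cX_N\times\cJ$, the projection $\cY\to\cJ$ is a microfibration. Its fibers are contractible by Lemma \ref{lem:slide} and the induction hypothesis. So $\cY$ is contractible, and Lemma \ref{lem:YX} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:poset}
$|\bI_{k,l}|\simeq\Rat_{\min(k,l)}$.
\end{theorem}
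\begin{proof}
By Propositions \ref{prop:least} and \ref{prop:main}, Lemma \ref{lem:cover}(i) applies to the sets $\cX_N$. Hence $|\bI_{k,l}|\simeq\cX$, and we conclude by Lemma \ref{lem:X}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Unknots and disks}

\begin{proof}[Proof of Theorem \ref{thm:unknots}]
The space $\Rat_m$ is connected, so this follows from Proposition \ref{prop:fiber} and Theorem \ref{thm:poset}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disks}]
We use the comparison diagram of \cite[\S8]{FMP}. Since $\tb<0$, the foliation $\cF$ has a positive singular point on the boundary. After reparametrizing and choosing $(p,v)$ there, $e$ is based. The smooth and contact isotopy extension theorems give a map of fibrations
\[
\xymatrix@M=7pt{
\Emb((\D^2,\cF),(M,\xi))\ar[r]\ar[d]&\cE_\cF\ar[r]\ar[d]&\cA_\cF\ar[d]\\
\Emb(\D^2,M)\ar[r]&\cE^\sm\ar[r]&\cA^\sm .}
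\]
Both total spaces are contractible, so the left vertical map is the loop map of the right one. By Lemma \ref{lem:based}(ii) and Theorem \ref{thm:unknots}, the right map has homotopy fiber $\Rat_m$ on the component of $e$. This gives the fiber sequence. The last assertion holds because $\pi_1(\Rat_m)=\Z$ for $m\geq1$.
\end{proof}

\subsection{The standard contact $3$-sphere}

\begin{proof}[Proof of Corollary \ref{cor:S3}]
The space of long smooth unknots in $\NS^3$ is contractible \cite{Hatcher}, so Theorem \ref{thm:unknots} gives the first equivalence. The group $\U(2)$ acts simply transitively on the unit vectors of $\xi_\std$, which gives the second \cite[\S7.4]{FMP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exotic}]
We recall why $\pi_2(\Rat_2)=\Z$. After a translation, an element of $\Rat_2$ is $(az+b)/(z^2+d)$ with $b^2+a^2d\neq0$. This resultant defines a fiber bundle over $\C^*$ with fiber $\{b^2+a^2d=1\}$. In the fiber, the complement of either line $\{a=0,\ b=\pm1\}$ is a copy of $\C^2$, and the two copies meet in $\C^*\times\C$. So the fiber is homotopy equivalent to $\NS^2$. As $\pi_2(\U(2))=0$, the first statement follows.

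A formal Legendrian embedding is a smooth embedding together with a homotopy from its derivative to a nowhere zero section of $\xi$. Long formal Legendrian unknots fiber over the contractible space of long smooth unknots. After trivializing $\xi_\std$, the fiber is the homotopy fiber of $\Omega\NS^1\to\Omega\NS^2$. Each of its components is equivalent to a component of $\Omega^2\NS^2$, whose second homotopy group is $\pi_4(\NS^2)=\Z/2$. Hence twice the generator is formally trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tori}]
The group of contactomorphisms of $(\NS^3,\xi_\std)$ fixed near a point is contractible \cite{EM}. So is the diffeomorphism group of a solid torus relative to its boundary \cite{Hatcher}. These groups fiber over $\Leg_{(p,v)}(\NS^3,\xi_\std,\Lambda)$ and $\CStr(C(\Lambda),\xi_\std)$ respectively, and in both cases the fiber is equivalent to $\Cont(C(\Lambda),\xi_\std)$; see \cite[\S2.2]{FMP}. Both bases are thus weakly equivalent to the classifying space of this group. Apply Corollary \ref{cor:S3}.
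\end{proof}

\end{document}
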